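\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\V}{\mathcal V}
\newcommand{\Tube}{\mathcal T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\title[The Hassell--Tacy estimate at the critical exponent]{The Hassell--Tacy estimate at the critical exponent\\ on manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed $n$-manifold without conjugate points and let $q=\frac{2(n+1)}{n-1}$. We prove that Laplace eigenfunctions of frequency $\lambda$ satisfy $\|u\|_q\le C\lambda^{1/q}(\log\lambda)^{-1/2}\|u\|_2$. Thus the estimate of Hassell and Tacy for $p>q$ holds at the endpoint with no loss. The best previous gain, even under nonpositive curvature, was $(\log\lambda)^{-1/q}$, and that gain is optimal for spectral windows of width $1/\log\lambda$. We go past it by proving the sharp critical spectral projection bound for all windows of width at least $(\log\lambda)^{-(n+1)/(n-1)}$.
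\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$. Let $\Delta\ge0$ be its Laplacian and let $P=\sqrt\Delta$. Put
\[
q=\frac{2(n+1)}{n-1},\qquad
\mu(p)=\begin{cases}\frac{n-1}2\big(\frac12-\frac1p\big),&2\le p\le q,\\[3pt]
\frac{n-1}2-\frac np,&q\le p\le\infty,\end{cases}
\]
so that $\mu(q)=1/q$. Sogge \cite{So88} proved that on every such manifold
\begin{equation}\label{sogge}
\|\one_{[\lambda,\lambda+1]}(P)\|_{2\to p}\lesssim\lambda^{\mu(p)},\qquad \lambda\ge1 .
\end{equation}

\subsection*{Previous results}
Building on B\'erard \cite{Be}, Hassell and Tacy \cite{HT} proved that solutions of $Pu=\lambda u$ satisfy
\begin{equation}\label{HT}
\|u\|_p\le C_p\,\lambda^{\mu(p)}(\log\lambda)^{-1/2}\|u\|_2,\qquad p>q,
\end{equation}
if $M$ has nonpositive curvature or is a surface without conjugate points. Their constant blows up as $p\downarrow q$, and they asked whether any logarithmic gain holds at $p=q$. Bonthonneau \cite{Bo} extended \eqref{HT} to all manifolds without conjugate points, and Canzani and Galkowski \cite{CG} weakened the hypothesis further.

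At $p=q$ and under nonpositive curvature, Sogge \cite{So17} gained a power of $\log\log\lambda$, and Blair and Sogge \cite{BS19} gained a power of $\log\lambda$. That power was improved by Blair, Huang and Sogge \cite{BHS}. Huang and Sogge \cite{HS} then proved
\begin{equation}\label{HS}
\|\one_{[\lambda,\lambda+1/\log\lambda]}(P)\|_{2\to p}\lesssim\lambda^{\mu(p)}(\log\lambda)^{-\mu(p)},\qquad 2<p\le q .
\end{equation}
Very recently Zhang \cite{Zh} proved \eqref{HS} on all manifolds without conjugate points. As far as we know, \eqref{HS} is the best bound available for eigenfunctions in either class of manifolds. It is sharp on flat manifolds for windows of this width.

More is known when the geodesic flow behaves uniformly. The gain is $(\log\lambda)^{-1/2}$ for all $p>2$ if the curvature is negative \cite{HS} or the flow is Anosov \cite{Zh}. There are power savings on flat tori; see for instance \cite{BHS}. Blair \cite{Bl} obtains gains for $p<q$ from uniform bounds on the growth of the linearized flow.

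\subsection*{New results}

\begin{thm}\label{main}
Suppose that $(M,g)$ has no conjugate points. There is $C$ such that for all $\lambda\ge 3$ and $0<\delta\le1$,
\[
\|\one_{[\lambda,\lambda+\delta]}(P)\|_{2\to q}\le C\lambda^{1/q}\big(\delta^{1/q}+(\log\lambda)^{-1/2}\big).
\]
\end{thm}

\begin{cor}\label{cor}
Suppose that $(M,g)$ has no conjugate points. Let $\lambda\ge3$ and $\|u\|_2=1$. Suppose that $Pu=\lambda u$, or more generally that $u$ has spectrum in $[\lambda,\lambda+(\log\lambda)^{-\frac{n+1}{n-1}}]$. Then, with $C$ independent of $p$,
\begin{align*}
\|u\|_p&\le C\lambda^{\mu(p)}(\log\lambda)^{-1/2},&& q\le p\le\infty,\\
\|u\|_p&\le C\lambda^{\mu(p)}(\log\lambda)^{-\frac{n+1}{n-1}\mu(p)},&&2\le p\le q.
\end{align*}
Moreover $\|u\|_1\ge C^{-1}\lambda^{-\frac{n-1}4}(\log\lambda)^{\frac{n+1}4}$.
\end{cor}

The corollary follows from the theorem by H\"older's inequality and the bound $\|\one_{[\lambda,\lambda+1/\log\lambda]}(P)\|_{2\to\infty}\lesssim\lambda^{\frac{n-1}2}(\log\lambda)^{-1/2}$ of \cite{Be,Bo}.

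So \eqref{HT} holds at $p=q$, and its constant does not blow up. For every $2<p\le q$, the exponent of $\log\lambda$ that \eqref{HS} gives for eigenfunctions is multiplied by $\frac{n+1}{n-1}$. On a surface without conjugate points, for example a nonpositively curved surface of genus two containing a flat cylinder, we obtain
\[
\|u\|_6\lesssim\lambda^{1/6}(\log\lambda)^{-1/2}\qquad\text{in place of}\qquad\|u\|_6\lesssim\lambda^{1/6}(\log\lambda)^{-1/6}.
\]
We do not improve the power of the logarithm for $p>q$, or for Anosov flows.

Theorem \ref{main} is sharp for $\delta\ge(\log\lambda)^{-q/2}$. On $\R^n/2\pi\Z^n$, with $\lambda\in\mathbb N$, the function $\sum_{|k'|\le\sqrt{\lambda\delta}}e^{i(\lambda x_1+k'\cdot x')}$ has spectrum in $[\lambda,\lambda+\delta]$, and the ratio of its $L^q$ and $L^2$ norms is $\gtrsim(\lambda\delta)^{1/q}$. In particular the window in Corollary \ref{cor} is the widest possible, up to a constant factor.

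\subsection*{Method}
Windows narrower than $1/\log\lambda$ involve times longer than $\log\lambda$, for which no global parametrix is available. We show that the $L^q$ norm is carried by a small number of thin geodesic tubes (Section \ref{s:tubes}), and we follow each tube for a time adapted to it. Near a geodesic, $u$ is described by a Schr\"odinger equation with a quadratic potential (Section \ref{s:beams}). This equation satisfies a global Strichartz estimate (Section \ref{s:linear}). There are three cases.
\begin{itemize}
\item The tube does not return to itself in time $c\log\lambda$. Then it carries mass $O(1/\log\lambda)$, and the Strichartz estimate suffices.
\item The tube is nearly periodic and the flow along it expands slowly. Then we can follow it up to time about $(\log\lambda)^{q/2}$, and the Strichartz norm is shared among many periods.
\item The tube is nearly periodic and the flow expands by a power of $\lambda$ before that time. Then stopping times select many periods that are almost orthogonal.
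\end{itemize}
To add up the tubes without loss, we need a notion of period that is stable when the spatial scale changes by a power of $\lambda$. Section \ref{s:returns} provides it.

Several ideas are borrowed. The splitting by height comes from \cite{So17,BS19,BHS,HS}. Lemma \ref{strichartz} is a matrix version of the lens transform (see \cite{Ca}), and Zhang's proof of \eqref{HS} also controls the Jacobi determinant by fractional integration in time. The boundedness of $J^{-1}$ in Lemma \ref{det} is essentially due to Bonthonneau \cite{Bo}. Ehrenfest times that depend on the trajectory were used by Rivi\`ere \cite{Ri}. Lemma \ref{gap} is in the spirit of the Fine--Wilf periodicity theorem and of the virtual periods of \cite{CMY}.

\section{Conventions and quoted results}\label{s:prelim}

Write $d=n-1$ and $h=1/\lambda$, so that $q=2+4/d$. After rescaling the metric we may assume that the injectivity radius exceeds $100$. We identify vectors with covectors, give $S^*M$ the Sasaki distance, and write $\varphi_t$ for the geodesic flow. Then
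\begin{equation}\label{short}
\dist(\varphi_t\rho,\rho)=|t|\qquad(|t|\le100),
\end{equation}
and the first two derivatives of $\varphi_t$ are $O(e^{C|t|})$. The $a$-neighbourhood of a curve $\gamma$ is denoted by $\Tube_a(\gamma)$.

By \eqref{sogge}, monotonicity in $\delta$, and splitting into real and imaginary parts, Theorem \ref{main} reduces to the following statement.

\begin{prop}\label{goal}
There is $c_0>0$ with the following property. Let $\lambda$ be large, $100\le T\le c_0\log\lambda$ and $\delta=T^{-q/2}$. Let $\V$ be the range of $\one_{[\lambda,\lambda+\delta]}(P)$. Then $h\int_M|u|^q\lesssim\delta$ for every real $u\in\V$ with $\|u\|_2=1$.
\end{prop}

We fix such a $u$ for the rest of the paper, and put
\begin{gather*}
m=4^d+1,\qquad \epsilon=\frac1{1000m},\qquad\Lambda=\lambda^{\epsilon},\qquad N=\Lambda^{1/4},\\
r_0=h^{1/2}\Lambda,\qquad r=h^{1/2}\Lambda^3,\qquad R_i=h^{1/2}\Lambda^{20i}\quad(1\le i\le m).
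\end{gather*}
Note that $R_i\le h^{1/2}\lambda^{1/50}$. All constants $C$, $c$ and all implicit constants are independent of $\lambda$, $T$, $u$ and $c_0$. The constant $c_0$ is chosen last. We take it so small that each of the finitely many factors $e^{CT}$ below is at most $\Lambda^{1/4}$. We call a term \emph{negligible} if it is $O(e^{CT}\lambda^{-c})$ with $c>0$. For small $c_0$, negligible terms are $O(\delta)$.

Fix a Schwartz function $\chi$ with $0\le\chi\le1$, $\chi\ge\frac12$ on $[0,1]$ and $\supp\hat\chi\subset[-1,1]$. Fix a real $\beta\in C_c^\infty((\frac12,2))$ equal to $1$ near $1$. Besides \eqref{sogge} we use the following results.

\smallskip
\noindent\textbf{(A) B\'erard's kernel bound.} Let $\phi_0\in C_c^\infty((-1,1))$ equal $1$ near $0$. If $M$ has no conjugate points and $1\le T\le\log\lambda$, then
\[
Q_1=\frac1{2\pi T}\int(1-\phi_0(t))\,\widehat{\chi^2}(t/T)\,e^{it(P-\lambda)}\,dt
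\quad\text{satisfies}\quad\|Q_1\|_{1\to\infty}\lesssim\lambda^{d/2}e^{CT}.
\]
This is the long-time kernel estimate of \cite[\S3]{HT} and \cite[(2.19)]{HS}. It rests on B\'erard's exponential bounds for the Hadamard parametrix \cite{Be}, which hold without conjugate points in all dimensions by \cite{Bo}; see also \cite[\S3]{Ke}.

\smallskip
\noindent\textbf{(B) The Kakeya--Nikodym inequality} of Blair and Sogge \cite[Theorem 1.1]{BS17}. Let $\|\psi\|_{KN}=\sup_\gamma\|\psi\|_{L^2(\Tube_{h^{1/2}}(\gamma))}$, where $\gamma$ runs over unit geodesic segments. Let $\frac{2(n+2)}n<p<q$. If $\|(h^2\Delta-1)^k\psi\|_2\le C_kh^k$ for all $k\ge0$, then
\[
\|\psi\|_p\lesssim\lambda^{\mu(p)}\big(\|\psi\|_{KN}+h^{d/4}\big)^{q/p-1}.
\]
In \cite{BS17} this is stated for $\|\psi\|_2=1$ and without the term $h^{d/4}$. To get our version, apply it to the normalization of $\psi+ae^{i\lambda\theta}$. Here $a$ is a fixed bump function with $\|a\|_2=C_0+1$, and $\theta$ is a fixed smooth real function with $|\nabla\theta|=1$ near $\supp a$.

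\smallskip
\noindent\textbf{(C) The semiclassical calculus} in the class $S_{1/2-\epsilon}$; see \cite{Zw} and \cite[\S3]{DG}. Let $S_\Lambda$ consist of the symbols with $|\partial^\alpha a|\le C_\alpha r_0^{-|\alpha|}$. Let $\Psi_\Lambda$ consist of the corresponding operators that are microlocalized in $\{\frac12\le|\xi|\le2\}$. Principal symbols are defined modulo $\Lambda^{-2}S_\Lambda$ and obey the usual rules for products and adjoints. If $A\in\Psi_\Lambda$ has principal symbol $a$, then $\|A\|_{2\to2}\lesssim\sup|a|+\Lambda^{-1}$. For bounded $t$, conjugation by $e^{itP}$ preserves $\Psi_\Lambda$ and transports principal symbols and microsupports by the homogeneous geodesic flow (Egorov's theorem). These statements are uniform on bounded sets of symbols. We use Egorov's theorem on $M$ only for $|t|\le2$.

\smallskip
We record two elementary lemmas.

\begin{lem}\label{avg}
Let $A_j$ be finitely many operators in a bounded subset of $\Psi_\Lambda$, with principal symbols $a_j$, and let $m_j>0$. Then
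\[
\sum_jm_j\|A_jf\|_2^2\lesssim\Big(\sup_{\rho\in S^*M}\int_{-1}^1\sum_jm_j|a_j(\varphi_t\rho)|^2dt+\Lambda^{-1}\sum_jm_j\Big)\big\|(1+(P-\lambda)^2)f\big\|_2^2 .
\]
The constant does not depend on the number of operators.
\end{lem}

\begin{proof}
We may assume $\sum m_j=1$. The operator $Q=\sum m_j\int_{-1}^1e^{itP}A_j^*A_je^{-itP}dt$ lies in a bounded subset of $\Psi_\Lambda$. Its principal symbol is $a=\sum m_j\int_{-1}^1|a_j|^2\circ\varphi_t\,dt$. The one-dimensional Sobolev inequality for $t\mapsto A_je^{-it(P-\lambda)}f$ gives
\[
\sum m_j\|A_jf\|_2^2\lesssim\langle Qf,f\rangle+\langle Q(P-\lambda)f,(P-\lambda)f\rangle .
\]
By Taylor's formula $a=a(x,\xi/|\xi|)\beta(|\xi|)+r_0^{-1}(|\xi|-1)b$ with $b\in S_\Lambda$ compactly supported. Hence $Q=Q'+r_0^{-1}\Op(b)(hP-1)$, where $\|Q'\|_{2\to2}\lesssim\sup_{S^*M}a+\Lambda^{-1}+hr_0^{-2}$. Since $hP-1=h(P-\lambda)$ and $hr_0^{-1}\le hr_0^{-2}=\Lambda^{-2}$, the lemma follows.
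\end{proof}

\begin{lem}\label{transv}
Let $\gamma$ be a unit geodesic segment, let $\pm\dot\gamma\subset S^*M$ be the set of unit vectors tangent to it, and let $0<a\le\theta\le1$. For any $\rho\in S^*M$, the set of $t\in[-1,1]$ such that $\varphi_t\rho$ lies over $\Tube_{2a}(\gamma)$ and $\dist(\varphi_t\rho,\pm\dot\gamma)\ge\theta$ has measure $O(a/\theta)$.
\end{lem}

\begin{proof}
We may assume that $a/\theta$ is small. Let $y(t)$ be the transverse Fermi coordinate, relative to $\gamma$, of the base point of $\varphi_t\rho$. At a time $t$ in the set, $|y(t)|\le2a$ and $|\dot y(t)|\gtrsim\theta$. The Christoffel symbols vanish on the axis, so $|\ddot y|\lesssim|y|$. Hence $|y(t')-y(t)|\gtrsim\theta|t'-t|$ for $|t'-t|\le c$. So the set meets each interval of length $c$ in a set of diameter $O(a/\theta)$.
\end{proof}

\section{Reduction to a few tubes}\label{s:tubes}

Let $\Theta=\lambda^{d/4}e^{C_1T}$, where $C_1$ is a large constant, and let $\Omega=\{|u|\le\Theta\}$.

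\begin{lem}\label{high}
$h\int_{M\setminus\Omega}|u|^q\lesssim\delta$.
\end{lem}

\begin{proof}
Write $\chi^2(T(P-\lambda))=Q_0+Q_1$ with $Q_1$ as in (A). The operator $Q_0$ is a function of $P$ bounded by $C_kT^{-1}(1+|P-\lambda|)^{-k}$ for every $k$. So \eqref{sogge} gives $\|Q_0\|_{q'\to q}\lesssim\lambda^{2/q}/T$.

Let $Y=\int_{M\setminus\Omega}|u|^q$ and $f=|u|^{q-2}u\one_{M\setminus\Omega}$. Then $\|f\|_{q'}=Y^{1/q'}$ and $\|f\|_1\le Y/\Theta$. Since $T\delta\le1$, we have $u=\chi(T(P-\lambda))u'$ with $\|u'\|_2\le2$. Therefore
\[
Y^2=\langle u,f\rangle^2\le4\langle(Q_0+Q_1)f,f\rangle\le C\lambda^{2/q}T^{-1}Y^{2/q'}+C\lambda^{d/2}e^{CT}\Theta^{-2}Y^2 .
\]
For large $C_1$ the last term is at most $Y^2/2$. Hence $Y\lesssim\lambda T^{-q/2}$.
\end{proof}

\begin{lem}\label{few}
There are at most $5N$ unit geodesic segments $\gamma_\nu$ such that, with $E=\bigcup_\nu\Tube_r(\gamma_\nu)$, the quantity $h\int_{\Omega\setminus E}|u|^q$ is negligible.
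\end{lem}

\begin{proof}
We use a greedy selection (matching pursuit). Let $\sigma=\chi(P-\lambda)$ and write $u=\sigma g_0$ with $\|g_0\|_2\le2$. Given $g_k$, suppose there is a unit segment $\gamma_k'$ for which $f_k=\one_{\Tube_{h^{1/2}}(\gamma'_k)}\sigma g_k$ has $\|f_k\|_2^2\ge4/N$. Then put $g_{k+1}=g_k-\sigma f_k$. We have
\[
\|g_{k+1}\|_2^2=\|g_k\|_2^2-2\|f_k\|_2^2+\|\sigma f_k\|_2^2\le\|g_k\|_2^2-\|f_k\|_2^2 .
\]
So the process stops after $k_0\le N$ steps. With $\psi=\sigma g_{k_0}$ we get
\[
u=\psi+\sum_{k<k_0}\sigma^2f_k,\qquad\|\psi\|_{KN}^2\le4/N,\qquad\sum_k\|f_k\|_2^2\le4 .
\]
Fix $p$ as in (B). Since $\|g_{k_0}\|_2\le2$, (B) applies to $\psi$ and gives $\|\psi\|_p\lesssim\lambda^{\mu(p)-c}$.

Let $\gamma_k''$ be $\gamma'_k$ extended by length $2$ at both ends. We claim that
\begin{equation}\label{loc}
\|\sigma^2f_k\|_{L^2(M\setminus\Tube_r(\gamma_k''))}\lesssim\Lambda^{-1/2}\|f_k\|_2 .
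\end{equation}
Let $b(x)\in S_\Lambda$ be real, equal to $1$ on $\Tube_{h^{1/2}}(\gamma'_k)$ and supported in $\Tube_{2r_0}(\gamma'_k)$. Put $\theta=\Lambda r_0$. Let $a$ be a real cutoff of class $S_\Lambda$ on $S^*M$, equal to $1$ within distance $\theta$ of $\pm\dot\gamma'_k$ and supported within distance $2\theta$. Extend it homogeneously of degree $0$, and set $A=\Op(a\beta(|\xi|))$ and $A'=b(\beta(hP)-A^*)$. Then
\[
\sigma^2f_k=\sigma^2Af_k+(A'\sigma^2)^*f_k+O(h^\infty)\|f_k\|_2 .
\]
The principal symbol of $A'$ is $b(1-a)\beta$, so $\|A'\sigma^2\|_{2\to2}^2\lesssim\Lambda^{-1}$ by Lemmas \ref{avg} and \ref{transv}. The operator $\sigma^2$ is a superposition of the $e^{itP}$ with $|t|\le2$. By Egorov's theorem, $\sigma^2Af_k$ is $O(h^\infty)\|f_k\|_2$ outside $\Tube_{C\theta}(\gamma_k'')$. Since $C\theta\le r$, this proves \eqref{loc}.

Cut each $\gamma_k''$ into five unit segments; these are the $\gamma_\nu$. By \eqref{loc} and Cauchy--Schwarz, $\|u-\psi\|_{L^2(M\setminus E)}^2\lesssim N/\Lambda$. On $\Omega$ we have
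\[
|u|^q\lesssim\Theta^{q-p}|\psi|^p+\Theta^{q-2}|u-\psi|^2.
\]
Since $h\Theta^{q-p}\le e^{CT}\lambda^{-p\mu(p)}$ and $h\Theta^{q-2}\le e^{CT}$, the lemma follows.
\end{proof}

It remains to prove
\begin{equation}\label{remain}
h\int_{E\cap\Omega}|u|^q\lesssim\delta .
\end{equation}

\section{The linear model along a geodesic}\label{s:linear}

Fix a unit speed geodesic $\gamma:\R\to M$ and a parallel orthonormal frame $e_1,\dots,e_d$ of its normal bundle. The Jacobi equation reads $Y''+K(s)Y=0$, where the symmetric matrix $K(s)$ is bounded with all its derivatives. Let $\Phi(t,s)$ be the symplectic matrix taking $(Y(s),Y'(s))$ to $(Y(t),Y'(t))$, and let $\Phi(t)=\Phi(t,0)$. Then $\|\Phi(t,s)^{-1}\|=\|\Phi(t,s)\|\le e^{\kappa|t-s|}$ for a constant $\kappa\ge1$. Let $J(t,s)$ be the upper right block of $\Phi(t,s)$. Since there are no conjugate points, $J(t,s)$ is invertible for $t\ne s$. All constants below are uniform in $\gamma$.

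\begin{lem}\label{det}
If $|t-s|\ge1$, then $|\det J(t,s)|\gtrsim\|\Phi(t,s)\|$.
\end{lem}

\begin{proof}
Reversing the geodesic if necessary, assume $s<t$. The index form of a Jacobi field $Y$ on $[s,t]$ is
\[
\mathrm{Ind}(Y)=\int_s^t|Y'|^2-\langle KY,Y\rangle=\langle Y'(t),Y(t)\rangle-\langle Y'(s),Y(s)\rangle .
\]
On any interval, the index form is nonnegative on fields that vanish at the endpoints. So $Y$ minimizes it among fields with the same boundary values. Comparing with the field that decreases linearly to $0$ within distance $\frac12$ of each endpoint gives $\mathrm{Ind}(Y)\le C(|Y(s)|^2+|Y(t)|^2)$. Extending $Y$ linearly so that it vanishes at $s-1$ and $t+1$ gives $\mathrm{Ind}(Y)\ge-C(|Y(s)|^2+|Y(t)|^2)$.

The linear map $(Y(s),Y(t))\mapsto(-Y'(s),Y'(t))$ is symmetric, and $\mathrm{Ind}$ is its quadratic form. Hence
\begin{equation}\label{DN}
|Y'(s)|+|Y'(t)|\lesssim|Y(s)|+|Y(t)| .
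\end{equation}
Write $Y(t)=J_1Y(s)+JY'(s)$ with $J=J(t,s)$. Taking $Y(s)=0$ in \eqref{DN} gives $\|J^{-1}\|\lesssim1$. Taking $Y(t)=0$ gives $\|J^{-1}J_1\|\lesssim1$, so $\|J_1\|\lesssim\|J\|$. Using \eqref{DN} once more to bound $Y'(t)$, we get
\[
\|\Phi(t,s)\|\lesssim\|J\|\le\|J^{-1}\|^{d-1}|\det J|\lesssim|\det J|.\qedhere
\]
\end{proof}

With $D=-i\partial$, let $U(t,s)$ be the unitary propagator on $L^2(\R^d_z)$ of
\[
(D_s+H(s))\psi=0,\qquad H(s)=\tfrac12\big(|D_z|^2+\langle K(s)z,z\rangle\big),
\]
and let $U(t)=U(t,0)$. It is a metaplectic operator covering $\Phi(t,s)$; see \cite[Chapter 4]{Fo}. Thus $U(t)a^wU(t)^*=(a\circ\Phi(t)^{-1})^w$ for Weyl operators. For $t\neq s$ the kernel of $U(t,s)$ has modulus $(2\pi)^{-d/2}|\det J(t,s)|^{-1/2}$. By interpolation,
\begin{equation}\label{disp}
\|U(t,s)\|_{q'\to q}\lesssim|\det J(t,s)|^{-1/(d+2)} .
\end{equation}

\begin{lem}\label{strichartz}
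$\|U(\cdot)\psi\|_{L^q(\R\times\R^d)}\lesssim\|\psi\|_2$.
\end{lem}

\begin{proof}
It suffices to prove a uniform bound on each interval $[a,b]$. On it, $Z(t)=J(t,a-1)$ is invertible and $Z'Z^{-1}$ is symmetric. Therefore
\[
J(t,s)=Z(t)\int_s^t(Z^TZ)^{-1}(\tau)\,d\tau\;Z(s)^T ,
\]
since both sides solve the Jacobi equation in $t$ with the same data at $t=s$. Define an increasing function $\vartheta$ by $\vartheta'=|\det Z|^{-2/d}$. By Minkowski's determinant inequality, $\det^{1/d}$ is superadditive on positive matrices. Hence
\[
|\det J(t,s)|^{1/d}\ge\frac{|\vartheta(t)-\vartheta(s)|}{\sqrt{\vartheta'(t)\vartheta'(s)}} .
\]
Since $d/(d+2)=2/q$, \eqref{disp} gives
\[
\|U(t,s)\|_{q'\to q}\lesssim\vartheta'(t)^{1/q}\,\vartheta'(s)^{1/q}\,|\vartheta(t)-\vartheta(s)|^{-2/q}.
\]
The map $f\mapsto(f\,(\vartheta')^{-1/q'})\circ\vartheta^{-1}$ preserves $L^{q'}$ norms. It turns the bilinear form with this kernel into the form with kernel $|\vartheta_1-\vartheta_2|^{-2/q}$. That form is bounded on $L^{q'}\times L^{q'}$ by the Hardy--Littlewood--Sobolev inequality. The $TT^*$ argument completes the proof.
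\end{proof}

The next lemma is the source of the improvement over \eqref{HS}.

\begin{lem}\label{stop}
Let $1\le\ell\le3T$. There are $t_*\le4/\delta$ and a nonempty finite family $\mathcal I$ of intervals of length $\ell$ in $[0,t_*]$ such that $\|\Phi(t)\|\le e^{7\kappa T}$ on $[0,t_*]$ and, for all $\psi\in L^2(\R^d)$,
\[
\frac1{\#\mathcal I}\sum_{I\in\mathcal I}\|U(\cdot)\psi\|_{L^q(I\times\R^d)}\lesssim(\ell/T)^{1/2}\|\psi\|_2 .
\]
\end{lem}

\begin{proof}
\emph{Slow expansion.} Suppose that $\|\Phi(t)\|\le e^{4\kappa T}$ on $[0,1/\delta]$. Take the intervals $[j\ell,(j+1)\ell]$ with $0\le j\le1/(\delta\ell)$. By H\"older's inequality and Lemma \ref{strichartz}, the average is $\lesssim(\#\mathcal I)^{-1/q}\|\psi\|_2$. Finally
\[
(\#\mathcal I)^{-1/q}\le(\delta\ell)^{1/q}=\ell^{1/q}T^{-1/2}\le(\ell/T)^{1/2}.
\]

\emph{Fast expansion.} Otherwise, for $0\le j\le T/\ell$, let $t_j\le1/\delta$ be the first time $t\ge0$ at which $\log\|\Phi(t)\|=4\kappa\ell j$. Put $I_j=[t_j,t_j+\ell]$. If $t\in I_j$, $s\in I_k$ and $j\ne k$, then
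\[
\log\|\Phi(t,s)\|\ge\big|\log\|\Phi(t)\|-\log\|\Phi(s)\|\big|\ge4\kappa\ell|j-k|-2\kappa\ell\ge2\kappa\ell|j-k| .
\]
In particular $|t-s|\ge2$. By Lemma \ref{det} and \eqref{disp}, the operator with kernel $U(t,s)$ maps $L^{q'}(I_k\times\R^d)$ to $L^q(I_j\times\R^d)$ with norm
\[
\lesssim\ell^{2/q}e^{-2\ell|j-k|/(d+2)}\lesssim e^{-|j-k|/(d+2)} .
\]
For $j=k$ its norm is $O(1)$ by Lemma \ref{strichartz}. Schur's test and $TT^*$ give
\[
\sum_j\|U(\cdot)\psi\|^2_{L^q(I_j\times\R^d)}\lesssim\|\psi\|_2^2.
\]
There are at least $T/\ell$ intervals, so the claim follows from Cauchy--Schwarz.

In both cases let $t_*$ be the right endpoint of the last interval. Then $t_*\le1/\delta+\ell\le4/\delta$, and $\log\|\Phi\|\le4\kappa T+\kappa\ell\le7\kappa T$ on $[0,t_*]$.
\end{proof}

\section{A gap in the distances of near returns}\label{s:returns}

The first time at which an orbit returns close to its starting point depends on what ``close'' means. We show that it is essentially constant over a wide range of scales around one of the $R_i$.

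\begin{lem}\label{gap}
For every $\rho\in S^*M$ there are $R\in\{R_1,\dots,R_m\}$ and $\ell\in[50,T+1]$ such that
\begin{enumerate}
\item[(a)] either $\dist(\varphi_\ell\rho,\rho)\le R\Lambda^{-6}$ or $\ell=T$;
\item[(b)] $\dist(\varphi_t\rho,\rho)>R\Lambda^6$ for $1\le t\le\ell-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R_*=R_m\Lambda^6$ and $\mathcal R=\{t\in[1,T]:\dist(\varphi_t\rho,\rho)\le R_*\}$. If $\mathcal R$ is empty, take $\ell=T$ and any $R$. Assume from now on that it is not.

\emph{Step 1: a common period.} For $0\le t\le T$ let
\[
\mathcal D(t)=\max_{0\le s\le2T-t}\dist(\varphi_{s+t}\rho,\varphi_s\rho).
\]
Then $\mathcal D\le e^{CT}R_*$ on $\mathcal R$, and
\begin{equation}\label{sub}
\mathcal D(t-t')\le\mathcal D(t)+\mathcal D(t')\qquad(0\le t'\le t\le T).
\end{equation}
Indeed, if $s$ and $s+t-t'$ lie in $[0,2T]$, then so does at least one of $s+t$ and $s-t'$. Apply the triangle inequality through that time.

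Choose $\ell_0\in\mathcal R$. If some $t\in\mathcal R$ has $\dist(t,\ell_j\Z)\ge1$, let $\ell_{j+1}$ be this distance. Then $\ell_{j+1}\le\ell_j/2$, and repeated use of \eqref{sub} gives
\[
\mathcal D(\ell_{j+1})\le e^{CT}R_*+2T\mathcal D(\ell_j).
\]
The process stops after at most $\log_2T$ steps, and $(3T)^{\log_2T}\le e^{CT}$. We obtain $\ell_*\in[1,T]$ with $\mathcal D(\ell_*)\le e^{CT}R_*$ such that each $t\in\mathcal R$ satisfies $|t-k\ell_*|<1$ for some integer $k$. By \eqref{sub} again, $\mathcal D(|t-k\ell_*|)\le e^{CT}R_*$. It now follows from \eqref{short} that
\begin{equation}\label{multiple}
\ell_*\ge100,\qquad|t-k\ell_*|\le e^{CT}R_*,\qquad1\le k\le T .
\end{equation}

\emph{Step 2: linearization.} Take flow box coordinates $(\tau,\zeta)\in\R\times\R^{2d}$ centred at $\rho$, with uniform size and uniform derivative bounds, in which the flow is translation in $\tau$. The map $\varphi_{\ell_*}$ commutes with the flow. So on the ball of radius $e^{-CT}$ it induces a map of the $\zeta$ variable, of the form
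\[
\zeta\mapsto b+L\zeta+O(e^{C\ell_*}|\zeta|^2),\qquad\|L\|\le e^{C\ell_*}.
\]
Let $k\ge1$ and $k\ell_*\le T+1$. The point $\varphi_{k\ell_*}\rho$ lies within $k\mathcal D(\ell_*)\le e^{CT}R_*$ of $\rho$. Let $\zeta_k$ be its $\zeta$ coordinate. Iterating the map above gives
\begin{equation}\label{zetak}
\zeta_k=(1+L+\dots+L^{k-1})b+O(e^{CT}R_*^2)=\prod_{\omega^k=1,\ \omega\ne1}(L-\omega)\,b+O(h^{1/2}).
\end{equation}

\emph{Step 3: only boundedly many sizes occur.} For each eigenvalue of $L$, choose a nearest root of unity among those of order at most $T$. Let $\mathcal Z$ be the set of chosen roots, so that $\#\mathcal Z\le2d$. Distinct roots of unity of order at most $T$ are $\gtrsim T^{-2}$ apart. So those outside $\mathcal Z$ are at distance $\gtrsim T^{-2}$ from every eigenvalue. Put
\[
\Pi_k(x)=\prod_{\omega^k=1,\ \omega\notin\mathcal Z\cup\{1\}}(x-\omega).
\]
Then $\|\Pi_k(L)\|\le(1+\|L\|)^k\le e^{CT}$. Let $x$ be an eigenvalue of $L$. The root of $\Pi_k$ closest to $x$ is at distance $\gtrsim T^{-2}$ from it. For $j\ge2$, the $j$th closest is at distance $\gtrsim j/k$. Hence
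\[
|\Pi_k(x)|\ge T^{-2}c^k\,k!/k^k\ge e^{-CT}.
\]
So $|\det\Pi_k(L)|\ge e^{-CT}$, and therefore $\|\Pi_k(L)^{-1}\|\le e^{CT}$. Consequently the length of the vector $\prod(L-\omega)b$ in \eqref{zetak} is within a factor $e^{CT}$ of one of the numbers
\begin{equation}\label{sizes}
\Big|\prod_{\omega\in\mathcal Z'}(L-\omega)\,b\Big|,\qquad\mathcal Z'\subset\mathcal Z .
\end{equation}

There are at most $4^d<m$ such numbers, and the intervals $[R_i\Lambda^{-9},R_i\Lambda^9]$ are disjoint. Choose $R=R_i$ whose interval contains none of these numbers. If no $t\in[1,T]$ has $\dist(\varphi_t\rho,\rho)\le R\Lambda^6$, take $\ell=T$.

Otherwise let $t$ be the least such time, and let $k$ be as in \eqref{multiple}. The $\zeta$ coordinate of $\varphi_t\rho$ is $\zeta_k$, so $|\zeta_k|\lesssim R\Lambda^6$. The corresponding number \eqref{sizes} is then at most $R\Lambda^9$, and hence less than $R\Lambda^{-9}$. So $|\zeta_k|\le R\Lambda^{-7}$. Let $\ell=t+O(R\Lambda^6)$ be the time at which the orbit crosses $\tau=0$. Then (a) holds, and (b) holds by the minimality of $t$.
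\end{proof}

\section{Comparison with the linear model}\label{s:beams}

Fix $\rho\in S^*M$ and $R\in\{R_1,\dots,R_m\}$. We use the notation of Section \ref{s:linear} for the geodesic $\gamma$ with $\dot\gamma(0)=\rho$. Call an interval containing $0$ \emph{controlled} if its length is at most $\Lambda$ and $\|\Phi(s)\|\le\Lambda$ on it. The interval $[-2T,2T]$ is controlled. So is $[-3,t_*+3]$, with $t_*$ as in Lemma \ref{stop}.

For a small constant $y_0$, the Fermi map
\[
F(s,y)=\exp_{\gamma(s)}\Big(\sum y_je_j(s)\Big),\qquad s\in\R,\quad|y|<y_0,
\]
is a local diffeomorphism with uniform bounds. It is injective when $s$ is restricted to an interval of length $10$. The metric $F^*g$ satisfies
\begin{equation}\label{fermi}
g^{ss}=1+\langle K(s)y,y\rangle+O(|y|^3),\qquad g^{sj}=O(|y|^2),\qquad g^{jk}=\delta^{jk}+O(|y|^2).
\end{equation}
Here $O(|y|^k)$ denotes a smooth function with uniformly bounded derivatives that vanishes to order $k$ at $y=0$.

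\subsection{Geodesics}
Let $(\xi_s,\eta)$ be dual to $(s,y)$, and put
\[
\zeta=(y,\eta),\qquad\Xi=\Phi(s)^{-1}\zeta .
\]
Over a controlled interval, $\Xi$ is an $O(\Lambda)$-Lipschitz function of the unit covector. For unit covectors with $\xi_s>0$ and $\zeta$ small, Hamilton's equations and \eqref{fermi} give
\[
\frac{ds}{dt}=1+O(|\zeta|^2),\qquad\frac{d\zeta}{ds}=(\eta,-K(s)y)+O(|\zeta|^2).
\]
So $|d\Xi/ds|\lesssim\Lambda^3|\Xi|^2$ over a controlled interval. Since $\Lambda^4R^2\le h^{1/2}$, a continuity argument gives the following fact.
\begin{itemize}
\item[($*$)] A trajectory that starts with $\xi_s>0$ and $|\Xi|\lesssim R$ over a controlled interval continues over the whole interval. Along it, $\Xi$ and $s-t$ are constant up to $O(h^{1/2})$.
\end{itemize}

\begin{lem}\label{lift}
Let $\rho_1\in S^*M$, $50\le\ell\le T+1$ and $0\le t_1\le\ell$ satisfy $\dist(\varphi_{-t_1}\rho_1,\rho)\le R$. Let $s_1=t_1+j\ell$, where either $j=0$, or $j\in\mathbb N$ and $\dist(\varphi_\ell\rho_1,\rho_1)\le R\Lambda^{-6}$. Suppose that $[-2,s_1+3]$ is controlled.

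Then the orbit segment $\varphi_{[0,1]}\rho_1$ has a lift $\Gamma$ under $F$ on which $\xi_s>0$ and $s\in[s_1-\frac12,s_1+\frac32]$. Moreover $|\Xi|\le C_2R$ at every unit covector within distance $R\Lambda^{-2}$ of $\Gamma$, where $C_2$ depends only on $M$.
\end{lem}

\begin{proof}
Lift $\rho'=\varphi_{-t_1}\rho_1$ to a covector with $|s|+|\Xi|\lesssim R$. By ($*$), its trajectory satisfies $|\Xi|\lesssim R$ and $s=t+O(R)$. We claim that
\begin{equation}\label{comeback}
\dist(\varphi_{s_1}\rho',\rho_1)\lesssim R\Lambda^{-3}.
\end{equation}
This is trivial if $j=0$. Otherwise $\dist(\varphi_\ell\rho',\rho')\le R\Lambda^{-5}$, and we lift $\varphi_\ell\rho'$ next to $\rho'$. By ($*$), the values of $s$ and $\Xi$ on these two trajectories differ by $O(R\Lambda^{-5})$ at each time $t\in[0,s_1]$. Hence $\dist(\varphi_{t+\ell}\rho',\varphi_t\rho')\lesssim R\Lambda^{-4}$ for these $t$. Summing over $t=t_1,\dots,t_1+(j-1)\ell$ and using $j\le\Lambda$ gives \eqref{comeback}.

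By \eqref{comeback}, $\varphi_{[0,1]}\rho_1$ has a lift within $O(R\Lambda^{-3})$ of the part $s_1\le t\le s_1+1$ of the lifted trajectory of $\rho'$. The conclusion follows because $\Xi$ is $O(\Lambda)$-Lipschitz.
\end{proof}

\subsection{Waves}
Fix a real $\phi\in C_c^\infty(\{|y|<y_0\})$ equal to $1$ near $0$. For $f\in\V$, and with $y=h^{1/2}z$, put
\[
\tilde f(s,z)=h^{d/4}\phi(y)f(F(s,y)),\qquad v[f](s)=\tfrac12e^{-i\lambda s}(1+hD_s)\tilde f(s,\cdot).
\]
Norms of these functions are taken with respect to $dz$ or $ds\,dz$. Since $u$ is real, $hD_s\tilde u$ is purely imaginary. Hence
\begin{equation}\label{real}
|\tilde u|\le2|v[u]| .
\end{equation}

Fix a real $a\in C_c^\infty(\R^{2d})$ equal to $1$ on the ball of radius $C_2$. Let $X(s)$ be the Weyl quantization of $a(\Xi/R)$, in which $(y,\eta)$ is replaced by $(y,hD_y)=h^{1/2}(z,D_z)$. Then $X(s)=U(s)X(0)U(s)^*$. Define
\[
w[f](s)=X(s)v[f](s),\qquad Wf=w[f](0).
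\]

Over a controlled interval $a(\Xi/R)$ belongs to $S_\Lambda$, because $R/\Lambda\ge r_0$. Also $f=\beta(hP)f$ for $f\in\V$. Cut off smoothly to an $s$-interval of length at most $3$ inside a controlled interval, and return to the variables $(s,y)$. Then the maps $f\mapsto e^{i\lambda s}v[f]$ and $f\mapsto e^{i\lambda s}w[f]$ are given, up to $O(h^\infty)$, by operators in a bounded subset of $\Psi_\Lambda$. Apart from the cutoffs, their principal symbols are
\begin{equation}\label{symbols}
\tfrac12(1+\xi_s)\qquad\text{and}\qquad\tfrac12(1+\xi_s)\,a(\Xi/R).
\end{equation}

\begin{lem}\label{capture}
In the situation of Lemma \ref{lift}, let $\tilde\tau$ be the $r$-neighbourhood of the base curve of $\Gamma$. Then $\|v[u]-w[u]\|_{L^2(\tilde\tau)}^2\lesssim\Lambda^{-1}$.
\end{lem}

\begin{proof}
Let $b(s,y)\in S_\Lambda$ equal $1$ on $\tilde\tau$ and vanish outside the $2r$-neighbourhood of the base curve. We apply Lemma \ref{avg} to the operator with principal symbol $\frac12b\,(1+\xi_s)(1-a(\Xi/R))$. Let $\theta=R\Lambda^{-2}$. On $S^*M$, this symbol vanishes within distance $\theta$ of $\Gamma$, by Lemma \ref{lift}. Within distance $\theta$ of the opposite covectors $-\Gamma$ it is $O(R^2\Lambda^2)$, since $\xi_s=-1+O(|\zeta|^2)$ there. By Lemma \ref{transv}, an orbit segment of length $2$ spends time $O(r/\theta)=O(\Lambda^{-1})$ in the rest of its support.
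\end{proof}

Let $B=\frac h2(\Delta-\lambda^2)$. It is a self-adjoint operator on $\V$ of norm at most $2\delta$.

\begin{lem}\label{propagate}
If $f\in\V$ and $s$ lies in a controlled interval, then
\[
\|w[f](s)-U(s)We^{isB}f\|_2\lesssim h^{1/4}\|f\|_2 .
\]
\end{lem}

\begin{proof}
Let $\|f\|_2=1$. Let $\Sigma^k$ be the space with norm $\sum_{|\alpha|+|\alpha'|\le k}\|z^\alpha D_z^{\alpha'}\psi\|_2$, and let $\Sigma^{-k}$ be its dual. Let $\mathsf n(s)$ be the sum, over $j,k\in\{0,1\}$, of the norms of $(hD_s)^j((B^kf)\circ F)(s,\cdot)$ in $L^2(|y|<y_0,\,dy)$. All semiclassical Sobolev norms of $f$ and $Bf$ are $O(1)$. So the integral of $\mathsf n$ over a unit interval is $O(1)$. By the Sobolev inequality in $s$, also $\sup\mathsf n\lesssim h^{-1/2}$.

By \eqref{fermi},
\begin{align*}
(g^{ss})^{-1}(\Delta-\lambda^2)={}&D_s^2-\lambda^2+|D_y|^2+\lambda^2\langle Ky,y\rangle\\
&+\lambda^2O(|y|^3)+O(|y|^2)D_yD_{s,y}+O(|y|)D_{s,y}.
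\end{align*}
Apply this to $f\circ F$, multiply by $\frac h2h^{d/4}\phi$, and substitute $y=h^{1/2}z$. The terms in the second line become
\[
h^{1/2}O(|z|^3),\quad h^{1/2}O(|z|^2)D_z(hD_s),\quad hO(|z|^2)D_z^2,\quad h^{1/2}O(|z|)(hD_s),\quad hO(|z|)D_z .
\]
The commutator of $\phi$ with $|D_y|^2$ gives terms of the same types, since its coefficients vanish near $y=0$. On the left side, $(g^{ss})^{-1}=1+hO(|z|^2)$. Moving the $z$-derivatives in the error terms onto test functions, we obtain
\[
\tfrac h2(D_s^2-\lambda^2)\tilde f=G+e,\qquad G=\widetilde{Bf}-H\tilde f,
\]
with $\|G(s)\|_{\Sigma^{-2}}\lesssim\mathsf n(s)$ and $\|e(s)\|_{\Sigma^{-4}}\lesssim h^{1/2}\mathsf n(s)$.

From the definition of $v$,
\[
D_sv[f]=e^{-i\lambda s}(G+e),\qquad v[Bf]-Hv[f]=\tfrac12e^{-i\lambda s}\big((1+hD_s)G+h[D_s,H]\tilde f\big).
\]
Subtracting these gives
\begin{equation}\label{veq}
(D_s+H)v[f]=v[Bf]-\tfrac h2D_s(e^{-i\lambda s}G)+e',\qquad\|e'(s)\|_{\Sigma^{-4}}\lesssim h^{1/2}\mathsf n(s).
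\end{equation}

Define $\mathcal W(s):\V\to L^2(\R^d)$ by $\mathcal W(s)f=U(s)^*w[f](s)=X(0)U(s)^*v[f](s)$. Then
\[
D_s\mathcal W(s)f=X(0)U(s)^*(D_s+H)v[f].
\]
We have $\|X(0)\|_{L^2\to\Sigma^4}\lesssim(Rh^{-1/2})^4$ and $\|U(s)\|_{\Sigma^4\to\Sigma^4}\lesssim\|\Phi(s)\|^4$. So on a controlled interval
\[
\|X(0)U(s)^*\|_{\Sigma^{-4}\to L^2}\lesssim(Rh^{-1/2}\Lambda)^4\le\lambda^{1/10}.
\]
Insert \eqref{veq} and integrate in $s$. In the term containing $G$, integrate by parts using $D_sU^*=U^*H$. This gives
\[
\mathcal W(s)=W+i\int_0^s\mathcal W(t)B\,dt+\mathcal E(s),\qquad\|\mathcal E(s)\|_{\V\to L^2}\lesssim h^{1/2}\lambda^{1/10}\Lambda .
\]
The solution of this integral equation is
\[
\mathcal W(s)=We^{isB}+\mathcal E(s)+i\int_0^s\mathcal E(t)Be^{i(s-t)B}dt.
\]
The last two terms have norm $O(h^{1/2}\lambda^{1/10}\Lambda^2)=O(h^{1/4})$.
\end{proof}

We will expand the factor $e^{isB}$ in its Taylor series. For $f\in\V$ put $f^{(k)}=(B/2\delta)^kf\in\V$. Then
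\begin{equation}\label{taylor}
e^{isB}f=\sum_{k\ge0}\frac{(2i\delta s)^k}{k!}f^{(k)},\qquad\|f^{(k)}\|_2\le\|f\|_2 .
\end{equation}

\section{Summing over the tubes}\label{s:sum}

We now prove \eqref{remain}. Let $\rho_\nu$ be the initial vector of the segment $\gamma_\nu$ from Lemma \ref{few}. Lemma \ref{gap} assigns to it a radius $R$ and a length $\ell_\nu$. Call $\nu$ \emph{periodic} if the first alternative in Lemma \ref{gap}(a) holds. Otherwise call it \emph{aperiodic}; in that case $\ell_\nu=T$. Sorting by radius and by type gives at most $2m$ classes. It suffices to treat one class. So we assume that all $\nu$ have the same radius $R$ and the same type.

\subsection{A covering with controlled multiplicity}
For $\rho$ in a maximal $R$-separated subset of $S^*M$, let
\[
\mathcal S_\rho=\{\nu:\dist(\varphi_{-t}\rho_\nu,\rho)\le R\text{ for some }t\in[0,\ell_\nu]\}.
\]
Let $\mathcal N$ be the set of these $\rho$ with $\mathcal S_\rho\ne\emptyset$. For $\rho\in\mathcal N$ put
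\[
\ell_\rho=\max_{\nu\in\mathcal S_\rho}\ell_\nu,\qquad E_\rho=\bigcup_{\nu\in\mathcal S_\rho}\Tube_r(\gamma_\nu).
\]
By Lemma \ref{gap}(b) and the Lipschitz bound for the flow,
\begin{equation}\label{sep}
\dist(\varphi_s\rho,\varphi_{s'}\rho)>R\Lambda^4\qquad\text{if }|s|,|s'|\le2T\text{ and }1\le|s-s'|\le\ell_\rho-1 .
\end{equation}
The same holds with $(\rho_\nu,\ell_\nu)$ in place of $(\rho,\ell_\rho)$. If $\nu\in\mathcal S_\rho$ is periodic, then $\dist(\varphi_{\ell_\nu}\rho,\rho)\le e^{CT}R$, so \eqref{sep} forces $\ell_\nu>\ell_\rho-1$. Thus, for either type,
\[
\ell_\nu\le\ell_\rho\le\ell_\nu+1\qquad(\nu\in\mathcal S_\rho).
\]

Each $\nu$ belongs to $\mathcal S_\rho$ for $\approx\ell_\nu/R$ points $\rho$. For the upper bound, cover $\varphi_{[-\ell_\nu,0]}\rho_\nu$ by balls of radius $R$. For the lower bound, the points $\varphi_{-t}\rho_\nu$ with $t\in3R\Z\cap[0,\ell_\nu-1]$ are more than $2R$ apart, by \eqref{short} and \eqref{sep}. It follows that
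\begin{equation}\label{cover}
\one_E\lesssim\sum_{\rho\in\mathcal N}\frac R{\ell_\rho}\one_{E_\rho},\qquad\sum_{\rho\in\mathcal N}\frac R{\ell_\rho}\lesssim N,\qquad R\,\#\mathcal N\lesssim NT .
\end{equation}

\subsection{Mass bounds}
We write $v_\rho$, $w_\rho$, $W_\rho$ for the objects of Section \ref{s:beams} attached to $\rho$ and $R$.

\begin{lem}\label{mass}
For $f\in\V$,
\[
\sum_{\rho\in\mathcal N}R\,\|W_\rho f\|_2^2\lesssim\|f\|_2^2,\qquad\max_{\rho\in\mathcal N}\ell_\rho\|W_\rho f\|_2^2\lesssim\|f\|_2^2 .
\]
\end{lem}

\begin{proof}
Let $\phi_1\in C_c^\infty((-1,2))$ equal $1$ on $[0,1]$. For integers $0\le j\le\ell_\rho$, let $A_{\rho,j}\in\Psi_\Lambda$ represent the map $f\mapsto\phi_1(s-j)e^{i\lambda s}w_\rho[f]$. By \eqref{symbols}, its principal symbol on $S^*M$ is supported within distance $Ce^{\kappa j}R$ of $\pm\varphi_{[j-1,j+2]}\rho$.

Take $j=0$ and let $\rho$ vary. A given covector lies in $O(1/R)$ of these supports, because the relevant $\rho$ are $R$-separated and lie within $CR$ of two orbit segments of length $3$. Next fix $\rho$ and let $j$ vary. By \eqref{sep}, a given covector lies in $O(1)$ of the supports. Apply Lemma \ref{avg} with weights $R$ in the first case and weights $1$ in the second. The total weight is $O(NT)=O(\Lambda)$ in both cases, so
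\begin{equation}\label{massint}
\sum_{\rho\in\mathcal N}R\int_0^1\|w_\rho[f](s)\|_2^2\,ds\lesssim\|f\|_2^2,\qquad\int_0^{\ell_\rho}\|w_\rho[f](s)\|_2^2\,ds\lesssim\|f\|_2^2 .
\end{equation}

Let $0\le s\le\ell_\rho$, so that $\delta s\le2$. Lemma \ref{propagate} applied to $e^{-isB}f$, together with \eqref{taylor}, gives
\[
\|W_\rho f\|_2\le\sum_{k\ge0}\frac{4^k}{k!}\|w_\rho[f^{(k)}](s)\|_2+Ch^{1/4}\|f\|_2 .
\]
Take the two quadratic means that appear in \eqref{massint}, and use Minkowski's inequality. This proves the lemma.
\end{proof}

Put $\alpha_\rho=\sum_{k\ge0}\frac{8^k}{k!}\|W_\rho u^{(k)}\|_2$. By Lemma \ref{mass} and Minkowski's inequality,
\begin{equation}\label{alpha}
\sum_{\rho\in\mathcal N}R\,\alpha_\rho^2\lesssim1,\qquad\ell_\rho\alpha_\rho^2\lesssim1 .
\end{equation}

\subsection{The estimate for one family of tubes}

\begin{lem}\label{local}
For each $\rho\in\mathcal N$,
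\[
h\int_{E_\rho\cap\Omega}|u|^q\lesssim\Big(\frac{\ell_\rho\alpha_\rho^2}T\Big)^{q/2}+e^{CT}\frac N\Lambda .
\]
\end{lem}

\begin{proof}
We work along the geodesic of $\rho$. In the periodic case, let $\mathcal I$ be the family given by Lemma \ref{stop} with $\ell=2\ell_\rho$. In the aperiodic case $\ell_\rho=T$, and we let $\mathcal I$ consist of the single interval $[-1,T+2]$. By Lemma \ref{stop} or Lemma \ref{strichartz}, the average over $I\in\mathcal I$ of $\|U(\cdot)\psi\|_{L^q(I\times\R^d)}$ is $\lesssim(\ell_\rho/T)^{1/2}\|\psi\|_2$ for every $\psi$.

Let $w_0(s)=U(s)W_\rho e^{isB}u$. On the intervals of $\mathcal I$ we have $|2\delta s|\le8$. Expand $w_0$ by \eqref{taylor} and average over $\mathcal I$. We find an interval $I\in\mathcal I$ with
\begin{equation}\label{goodI}
\|w_0\|_{L^q(I\times\R^d)}\lesssim(\ell_\rho/T)^{1/2}\alpha_\rho .
\end{equation}

Let $\nu\in\mathcal S_\rho$, and let $t_\nu\in[0,\ell_\nu]$ satisfy $\dist(\varphi_{-t_\nu}\rho_\nu,\rho)\le R$. There is $s_\nu=t_\nu+j\ell_\nu$, with $j\ge0$, such that $[s_\nu-1,s_\nu+2]\subset I$. In the aperiodic case take $j=0$. In the periodic case such a $j$ exists because $I\subset[0,\infty)$ has length $2\ell_\rho\ge\ell_\nu+3$. The interval $[-2,s_\nu+3]$ is controlled. So Lemma \ref{lift} gives a lift of $\Tube_r(\gamma_\nu)$ that lies over $I$.

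Let $\tilde E\subset I\times\R^d$ be the union of these $O(N)$ lifted tubes, in the variables $(s,z)$. By Lemmas \ref{capture} and \ref{propagate},
\begin{equation}\label{L2err}
\|v_\rho[u]-w_0\|_{L^2(\tilde E)}^2\lesssim N\Lambda^{-1}+Th^{1/2}\lesssim N\Lambda^{-1}.
\end{equation}
At points of $\tilde E$ lying over $\Omega$ we have $|\tilde u|\le h^{d/4}\Theta=e^{C_1T}$. By \eqref{real}, also $|\tilde u|\le2|w_0|+2|v_\rho[u]-w_0|$. Hence at these points
\[
|\tilde u|^q\lesssim|w_0|^q+e^{CT}|v_\rho[u]-w_0|^2 .
\]
Since $\frac{dq}4-\frac d2=1$, we have $|\tilde u|^q\,ds\,dz=h\,|u\circ F|^q\,ds\,dy$ on $\tilde E$. The map $F$ has Jacobian comparable to $1$, and it takes the union of the lifted tubes onto $E_\rho$. Integrating and using \eqref{goodI} and \eqref{L2err} proves the lemma.
\end{proof}

\subsection{End of the proof}
By \eqref{cover} and Lemma \ref{local},
\[
h\int_{E\cap\Omega}|u|^q\lesssim\sum_{\rho\in\mathcal N}\frac R{\ell_\rho}\,h\int_{E_\rho\cap\Omega}|u|^q
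\lesssim T^{-q/2}\sum_{\rho\in\mathcal N}R\,\alpha_\rho^2\,(\ell_\rho\alpha_\rho^2)^{q/2-1}+e^{CT}\frac{N^2}\Lambda .
\]
By \eqref{alpha}, the first term is $O(T^{-q/2})=O(\delta)$. The second term equals $e^{CT}\Lambda^{-1/2}$, which is negligible. This proves \eqref{remain}. Together with Lemmas \ref{high} and \ref{few}, it gives Proposition \ref{goal}, and hence Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{Be} P.~B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. 155 (1977), 249--276.

\bibitem{Bl} M.~D. Blair, \emph{Nonconcentration of eigenfunctions in microlocal Kakeya--Nikodym norms: a phase space approach}, arXiv:2607.28882.

\bibitem{BHS} M.~D. Blair, X.~Huang and C.~D. Sogge, \emph{Improved spectral projection estimates}, arXiv:2211.17266.

\bibitem{BS17} M.~D. Blair and C.~D. Sogge, \emph{Refined and microlocal Kakeya--Nikodym bounds of eigenfunctions in higher dimensions}, Comm. Math. Phys. 356 (2017), 501--533; arXiv:1510.07724.

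\bibitem{BS19} M.~D. Blair and C.~D. Sogge, \emph{Logarithmic improvements in $L^p$ bounds for eigenfunctions at the critical exponent in the presence of nonpositive curvature}, Invent. Math. 217 (2019), 703--748.

\bibitem{Bo} Y.~Bonthonneau, \emph{The $\Theta$ function and the Weyl law on manifolds without conjugate points}, Doc. Math. 22 (2017), 1275--1283.

\bibitem{CG} Y.~Canzani and J.~Galkowski, \emph{Growth of high $L^p$ norms for eigenfunctions: an application of geodesic beams}, Anal. PDE 16 (2023); arXiv:2003.04597.

\bibitem{Ca} R.~Carles, \emph{Nonlinear Schr\"odinger equation with time dependent potential}, arXiv:0910.4893.

\bibitem{CMY} S.-N. Chow, J.~Mallet-Paret and J.~A. Yorke, \emph{A periodic orbit index which is a bifurcation invariant}, in Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem{DG} S.~Dyatlov and C.~Guillarmou, \emph{Microlocal limits of plane waves and Eisenstein functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014), 371--448.

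\bibitem{Fo} G.~B. Folland, \emph{Harmonic Analysis in Phase Space}, Princeton University Press, 1989.

\bibitem{HT} A.~Hassell and M.~Tacy, \emph{Improvement of eigenfunction estimates on manifolds of nonpositive curvature}, Forum Math. 27 (2015), 1435--1451; arXiv:1212.2540.

\bibitem{HS} X.~Huang and C.~D. Sogge, \emph{Curvature and sharp growth rates of log-quasimodes on compact manifolds}, Invent. Math. 239 (2025); arXiv:2404.13734.

\bibitem{Ke} B.~Keeler, \emph{A logarithmic improvement in the two-point Weyl law for manifolds without conjugate points}, arXiv:1905.05136.

\bibitem{Ri} G.~Rivi\`ere, \emph{Entropy of semiclassical measures in dimension 2}, Duke Math. J. 155 (2010).

\bibitem{So88} C.~D. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. 77 (1988), 123--138.

\bibitem{So17} C.~D. Sogge, \emph{Improved critical eigenfunction estimates on manifolds of nonpositive curvature}, Math. Res. Lett. 24 (2017); arXiv:1512.03725.

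\bibitem{Zh} C.~Zhang, \emph{Sharp logarithmic improvements for spectral projections}, arXiv:2612.01971.

\bibitem{Zw} M.~Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
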